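\documentclass[letterpaper, 11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\s}{\sigma}
\newcommand{\ft}{\widehat}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\rh}{r^{\mathrm{h}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}

\numberwithin{equation}{section}

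\begin{document}

\title[Small data blowup and scattering for quadratic NLS]
{Small data blowup and scattering for the quadratic nonlinear Schr\"odinger equation on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{quadratic nonlinear Schr\"odinger equation; complex time; Fujita exponent; finite time blowup; lifespan; scattering}
\subjclass[2020]{35Q55, 35B44}

\begin{abstract}
We study the nonlinear Schr\"odinger equation on $\R^d$ with the nonlinearity $u^p$, where $p\ge 2$ is an integer. We prove that arbitrarily small Schwartz data can blow up in finite time if and only if $p\le 1+\frac2d$. In particular, small data global well-posedness is false for $u^2$ on $\R^2$ and for $u^3$ on $\R$. In these two critical cases we find the exact constant in the exponentially long lifespan, and we prove global existence and scattering when the phase of the spatial mean avoids a thin exceptional set. Blowup follows from an inequality that compares the equation with the nonlinear heat equation through complex time. It also applies to mean-zero data on tori and to a cubic perturbation of the quadratic derivative equation. The global theory is carried out in an algebra generated by the translates of the fundamental solution.
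\end{abstract}

\maketitle

\section{Introduction}\label{SEC:intro}

This paper concerns the nonlinear Schr\"odinger equation (NLS) with a holomorphic power nonlinearity:
\begin{equation}\label{NLS0}
\begin{cases}
i\dt u+\Delta u=\lambda u^p\\
u|_{t=0}=\phi,
\end{cases}
\qquad (t,x)\in\R\times\R^d,
\end{equation}
where $u$ is complex-valued, $p\ge2$ is an integer, and $\lambda\in\C\setminus\{0\}$. We ask whether small, smooth and localized data lead to global solutions. The case of main interest is $d=p=2$. Multiplying $u$ by a constant, we can take $\lambda=-1$, so that the equation reads
\begin{equation}\label{NLS}
\dt u=i(\Delta u+u^p).
\end{equation}

In contrast with the nonlinearity $|u|^{p-1}u$, the rotation $u\mapsto e^{i\al}u$ is not a symmetry of \eqref{NLS} for general $\al$, and the $L^2$-norm is not conserved. The quadratic derivative NLS (dNLS)
\begin{equation}\label{dNLS}
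\dt u=i\dx^2u+u\dx u
\end{equation}
has the same features. Nevertheless, Chung, Guo, Kwon, and Oh \cite{CGKO} proved that \eqref{dNLS} is globally well-posed on the circle for small mean-zero data in $L^2$, and they gave an explicit large solution that blows up. Both results use the fact that \eqref{dNLS} is the viscous Burgers equation at imaginary time and inherits its Cole-Hopf transformation. (See \cite{KO} for recent ill-posedness results on related equations.) In the same way, \eqref{NLS} arises from the nonlinear heat equation
\begin{equation}\label{heat}
\partial_\tau v=\Delta v+v^p
\end{equation}
by putting $\tau=it$. No linearizing transformation is available here. We show that the parabolic equation still decides the small data problem.

Let us recall what is known about \eqref{NLS0}. Free waves decay like $t^{-d/2}$, so the critical case is $d(p-1)=2$. If $d(p-1)>2$, small localized data are global. This goes back to Strauss \cite{Strauss}, except for $(d,p)=(3,2)$, which is due to Hayashi and Naumkin \cite{HN3}; see also \cite{GMS3}. Three cases are left:
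\begin{equation}\label{cases}
(d,p)=(2,2),\quad (1,3),\quad (1,2).
\end{equation}
On $\R^2$, global results for quadratic equations, such as those of Delort \cite{Delort} and of Germain, Masmoudi, and Shatah \cite{GMS2}, require the nonlinearity to act like a derivative at low frequencies. This excludes $u^2$. In the first two cases of \eqref{cases}, Moriyama, Tonegawa, and Tsutsumi \cite{MTT} constructed wave operators for final states whose Fourier transform vanishes at the origin. For cubic nonlinearities on $\R$ containing $u^3$, Hayashi and Naumkin \cite{HN1,HN2} obtained global solutions under restrictions on the argument of the data near frequency zero, and Murphy and Pusateri \cite{MP} proved almost global existence for general small data. In the other direction, small data blowup is known for the nonlinearity $|u|^p$; see Ikeda and Wakasugi \cite{IW}, and Oh \cite{Oh} for the torus. These proofs depend on the sign of $|u|^p$. To our knowledge, small data global well-posedness of \eqref{NLS0} had been neither proved nor disproved in any of the cases \eqref{cases}.

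We need some notation for the main results. Fix $s=\max(2,d)$. For $\phi\in H^s$, let $T(\phi)\in(0,\infty]$ be the forward lifespan of the $H^s$-solution to \eqref{NLS} with $u|_{t=0}=\phi$. By the product estimate
\begin{equation}\label{tame}
\|u^p\|_{H^s}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{H^s},
\end{equation}
a finite lifespan forces $\int_0^{T(\phi)}\|u(t)\|^{p-1}_{L^\infty}dt=\infty$. Since $T$ is lower semicontinuous, we can define
\[
T_*(\phi)=\min_{\al\in\R}T(e^{i\al}\phi).
\]

\begin{theorem}[small data blowup]\label{THM:1}
Let $(d,p)$ be as in \eqref{cases}, and let $\phi\in\Sch(\R^d)$ be real-valued and not identically zero. If $p=3$, assume that $\int\phi\,dx\neq0$.

\smallskip\noindent
\textup{(i)} For every $\eps>0$, there is $\al\in\R$ such that the solution to \eqref{NLS} with initial data $\eps e^{i\al}\phi$ blows up in finite positive time. That is, $T_*(\eps\phi)<\infty$.

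\smallskip\noindent
\textup{(ii)} Suppose that $\int\phi\,dx\ne0$, and let $\psi\in\Sch(\R^d)$ be any complex-valued function. Then, for almost every $\mu\in\C$, the conclusion of \textup{(i)} holds with $\phi$ replaced by $\psi+\mu\phi$.

\smallskip\noindent
\textup{(iii)} If $p=2$, the conclusion of \textup{(i)} also holds on $\T^d$, for every $d\ge1$ and every smooth real-valued $\phi\not\equiv0$.
\end{theorem}

Thus all data in some neighborhood of $0$ in $\Sch(\R^d)$ are global if and only if $p$ exceeds the Fujita exponent $1+\frac2d$. (The positive half is reproved in Remark \ref{REM:super}.) Part (iii) with $\phi=\cos x$ shows that the global theorem of \cite{CGKO} for small mean-zero data fails when $\dx(u^2)$ is replaced by $u^2$.

We next determine when the first singularity appears. In the two critical cases, set
\begin{equation}\label{L}
c_0=\frac1{4\pi p^{d/2}},\qquad
L=\frac1{(p-1)c_0}=
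\begin{cases}
8\pi,&(d,p)=(2,2),\\
2\sqrt3\,\pi,&(d,p)=(1,3).
\end{cases}
\end{equation}

\begin{theorem}[sharp lifespan]\label{THM:2}
Let $\phi\in\Sch(\R^d)$ be real-valued with $\int\phi\,dx=1$. If $d(p-1)=2$, then
\[
\lim_{\eps\to0}\eps^{p-1}\log T_*(\eps\phi)=L.
\]
If $(d,p)=(1,2)$, then $T_*(\eps\phi)\sim\eps^{-2}$ for small $\eps$.
\end{theorem}

Here and below, $A\sim B$ means $A\lesssim B\lesssim A$, and $\ft f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. Our third result shows that, in the critical cases, blowup can occur only for a narrow range of phases.

\begin{theorem}[global existence and scattering]\label{THM:3}
Let $d(p-1)=2$, and let $\phi\in\Sch(\R^d)$ be complex-valued with $\int\phi\,dx=1$. There are $C,\eps_0>0$, depending only on an upper bound for $\|(1+|x|)e^{-i\Delta}\phi\|_{L^1}$, with the following property. If $0<\eps<\eps_0$ and
\begin{equation}\label{cusp}
\dist\big((p-1)\al,2\pi\Z\big)\ge C\eps^{p-1}\log\tfrac1\eps,
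\end{equation}
then the solution $u$ to \eqref{NLS} with initial data $\eps e^{i\al}\phi$ exists for all $t\ge0$ and satisfies
\[
\|u(t)\|_{L^\infty}\le(1+t)^{-\frac d2},\qquad
|\ft u(t,0)|\sim\Big|(\eps e^{i\al})^{1-p}-\frac{\log(1+t)}L\Big|^{-\frac1{p-1}}.
\]
Moreover, there is $u_+\in L^2(\R^d)$ such that $\|u(t)-e^{it\Delta}u_+\|_{L^2}=O(t^{-1/80})$ as $t\to\infty$.
\end{theorem}

For example, take $d=p=2$ and a real profile $\phi$ with $\int\phi\,dx=1$. On the circle of data $\eps e^{i\al}\phi$, every solution outside an arc $|\al|\lesssim\eps\log\frac1\eps$ scatters, with no phase correction. Some solution on that arc blows up, at time $\exp\big((8\pi+o(1))/\eps\big)$. We do not identify the exact phases that blow up, and we do not know whether they fill an interval.

Finally, we return to dNLS. On the real line, Schwartz data that are small in $L^1$ give global solutions to \eqref{dNLS}, by the Cole-Hopf transformation (Remark \ref{REM:CH}). An arbitrarily weak cubic term destroys this property.

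\begin{theorem}[small data blowup for a derivative nonlinearity]\label{THM:4}
Let $\beta>0$, and let $\phi\in\Sch(\R)$ be non-negative and not identically zero. For every $\eps>0$, there are $\al\in\R$, $T<\infty$, and a solution $u\in C([0,T);H^2(\R))$ to
\begin{equation}\label{dNLS2}
\dt u=i\dx^2u+u\dx u-i\beta u^3
\end{equation}
such that $u|_{t=0}=\eps e^{i\al}\phi$ and $\limsup_{t\to T-}\|u(t)\|_{H^2}=\infty$.
\end{theorem}

The proofs combine two tools.

\smallskip\noindent
{\bf (i) Continuation to complex time.}
Expand the solution with data $z\phi$ in powers of $z\in\C$. Each coefficient is holomorphic in $\tau=it$ on the half-plane $\RE\tau>0$, even though the solution need not be. The Schr\"odinger equation lives on the boundary of this half-plane and the heat equation lives inside it. The maximum principle therefore bounds the radius of convergence for \eqref{heat} from below by a geometric mean of the radii for \eqref{NLS}; see Proposition \ref{PROP:comp}. The argument needs no bound on the growth of the Schr\"odinger solutions, only their existence. Blowup for \eqref{NLS} then follows from Fujita's blowup for \eqref{heat} \cite{Fujita,Hayakawa}.

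The subharmonicity behind this argument is a classical idea of Hartogs. The study of \eqref{heat} in complex time was begun by Masuda \cite{Masuda}. On the circle and on bounded intervals, the equation at imaginary time was studied by Jaquette, Lessard, and Takayasu \cite{JLT}, and large blowup solutions were found by Jaquette \cite{Jaq} and by Fiedler and Stuke \cite{FS}. The latter authors deduce blowup from the fact that heteroclinic orbits of the heat flow are not entire functions of time.

\smallskip\noindent
{\bf (ii) Superpositions of point sources.}
A product of fundamental solutions emitted in the past is a multiple of another such fundamental solution. Their superpositions thus form an algebra in which the free flow is a contraction and the dispersive estimate is built in. In the critical cases, the product estimate alone misses global existence by a logarithm. We remove this loss by showing that, after integration over a dyadic time interval, old sources interact as if they were all located at the origin (Lemma \ref{LEM:key}). This reduces the dynamics to the equation $t\,m'=c_0m^p$ for $m(t)=\ft u(t,0)$. An equation of this type also underlies \cite{HN1,HN2}, and the dyadic scheme is in the spirit of the renormalization method of Bricmont, Kupiainen, and Lin \cite{BKL} for parabolic equations.

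\smallskip

Section \ref{SEC:CT} contains the comparison with the heat equation and the parabolic estimates that we need. Section \ref{SEC:PS} develops the existence and scattering theory. Theorems \ref{THM:1}, \ref{THM:2}, and \ref{THM:3} are proved in Section \ref{SEC:proof}, and Theorem \ref{THM:4} in Appendix \ref{SEC:APP}.

If $u(t)$ solves \eqref{NLS}, then so does $\overline{u(-t)}$. We use this symmetry to pass from positive to negative times.

\section{Continuation to complex time}\label{SEC:CT}

\subsection{Comparison of the radii of existence}\label{SUBSEC:comp}

In this subsection, the spatial domain is $\R^d$ or $\T^d$, and $d,p$ are arbitrary. We write $\|\cdot\|$ for a constant multiple of the $H^s$-norm such that $\|fg\|\le\|f\|\|g\|$. The operators $e^{\tau\Delta}$, $\RE\tau\ge0$, are contractions. They are strongly continuous in $\tau$, and holomorphic for $\RE\tau>0$.

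The contraction mapping principle gives the following standard facts, both for \eqref{NLS} and for \eqref{heat}. A solution that is bounded in $H^s$ on a finite time interval extends beyond it. The set of data whose solution exists on $[0,t]$ is open, and the solution map from this set to $C([0,t];H^s)$ is holomorphic.

\begin{definition}
Let $\phi\in H^s$. For $t\in\R$, let $r_\phi(t)\in(0,\infty]$ be the supremum of all $r$ such that, for every $z\in\C$ with $|z|\le r$, the solution to \eqref{NLS} with data $z\phi$ exists on the closed interval between $0$ and $t$. For $\tau>0$, define $\rh_\phi(\tau)$ in the same way for \eqref{heat}.
\end{definition}

The function $r_\phi(t)$ is lower semicontinuous in $(\phi,t)$ and non-increasing in $|t|$ on each half-line. Local theory gives $r_\phi(t)\gtrsim(1+|t|)^{-1}$, uniformly for $\phi$ in bounded sets.

\begin{lemma}\label{LEM:disc}
Let $\eps,t>0$. Then $T_*(\eps\phi)>t$ if and only if $r_\phi(t)>\eps$.
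\end{lemma}

\begin{proof}
Only the direct implication needs a proof. Let $u_z$ be the solution with data $z\phi$, and suppose that $T_*(\eps\phi)>t$. By compactness,
\[
M:=\sup\big\{\|u_z(t')\|:|z|=\eps,\ 0\le t'\le t\big\}<\infty.
\]
Let $t_1=\min_{|z|\le\eps}T(z\phi)$, and suppose that $t_1\le t$. For $t'<t_1$, the map $z\mapsto u_z(t')$ is holomorphic near the closed disc $|z|\le\eps$. By the maximum principle, $\|u_z(t')\|\le M$ on this disc. Hence every $u_z$ with $|z|\le\eps$ extends beyond $t_1$, a contradiction. Therefore $t_1>t$, and by openness the solutions exist on $[0,t]$ for $z$ in a slightly larger disc.
\end{proof}

The next proposition is the main step towards blowup. Let $d\PP(q)=\frac{dq}{\pi(1+q^2)}$, which is a probability measure on $\R$.

\begin{proposition}\label{PROP:comp}
For every $\phi\in H^s$ and $\tau>0$, we have
\begin{equation}\label{comp1}
\log\rh_\phi(\tau)\ge\int_\R\log r_\phi(\tau q)\,d\PP(q).
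\end{equation}
More generally, if $\psi\in H^s$ and $\phi_\theta=\phi+e^{i\theta}\psi$, then
\begin{equation}\label{comp2}
\log\rh_\phi(\tau)\ge\int_0^{2\pi}\!\!\int_\R\log r_{\phi_\theta}(\tau q)\,d\PP(q)\,\frac{d\theta}{2\pi}.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove \eqref{comp2}. Denote its right-hand side by $I\in(-\infty,\infty]$. For $\RE\zeta\ge0$, define $U_1(\zeta;\phi)=e^{\zeta\Delta}\phi$ and, for $n\ge2$,
\begin{equation}\label{Picard}
U_n(\zeta;\phi)=\zeta\int_0^1e^{(1-b)\zeta\Delta}\sum_{n_1+\dots+n_p=n}\ \prod_{j=1}^pU_{n_j}(b\zeta;\phi)\,db.
\end{equation}
By induction, $U_n$ is a homogeneous polynomial of degree $n$ in $\phi$, is continuous in $\zeta$, and is holomorphic for $\RE\zeta>0$. Its norm is at most the coefficient of $z^n$ in $x(|\zeta|)$, where $x'=x^p$ and $x(0)=z\|\phi\|$. Solving this equation, we get
\begin{equation}\label{apriori}
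\|U_n(\zeta;\phi)\|\le\big(C\|\phi\|(1+|\zeta|)\big)^n.
\end{equation}

For small $z$, the series $\sum_nz^nU_n(it;\phi)$ is the solution to \eqref{NLS} with data $z\phi$. Put
\[
M_n(t;\phi)=\sup_{0\le b\le1}\|U_n(ibt;\phi)\|.
\]
The solution on the interval between $0$ and $t$ is holomorphic in the disc $|z|<r_\phi(t)$. Hence Cauchy's estimate gives
\begin{equation}\label{Cauchy}
\limsup_{n\to\infty}\frac1n\log M_n(t;\phi)\le-\log r_\phi(t).
\end{equation}

By \eqref{apriori}, the subharmonic function $\log\|(1+\zeta)^{-n}U_n(\zeta;\phi_\theta)\|$ is bounded above on the half-plane. It is upper semicontinuous up to the boundary, so it is at most the Poisson integral of its boundary values. The function $\log|1+\zeta|$ equals its own Poisson integral. Thus, for $0<\tau'\le\tau$,
\[
\log\|U_n(\tau';\phi_\theta)\|\le\int_\R\log\|U_n(i\tau'q;\phi_\theta)\|\,d\PP(q)
\le\int_\R\log M_n(\tau q;\phi_\theta)\,d\PP(q).
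\]
The function $\mu\mapsto\log\|U_n(\tau';\phi+\mu\psi)\|$ is subharmonic on $\C$. Averaging over $\theta$, we obtain
\[
\frac1n\log\sup_{0\le\tau'\le\tau}\|U_n(\tau';\phi)\|
\le\int_0^{2\pi}\!\!\int_\R\frac1n\log M_n(\tau q;\phi_\theta)\,d\PP(q)\,\frac{d\theta}{2\pi}.
\]
By \eqref{apriori}, the integrands are bounded above by $C+\log(1+\tau|q|)$, which is integrable and independent of $n$. By Fatou's lemma and \eqref{Cauchy}, the upper limit of the left-hand side is at most $-I$.

Consequently, $\sum_nz^nU_n(\,\cdot\,;\phi)$ converges absolutely in $C([0,\tau];H^s)$ whenever $|z|<e^I$. By \eqref{Picard}, its sum solves \eqref{heat} with data $z\phi$. Hence $\rh_\phi(\tau)\ge e^I$.
\end{proof}

\begin{remark}
Equality holds in \eqref{comp1} for $p=2$ and $\phi\equiv1$ on $\T^d$. Indeed, $r_\phi(t)=|t|^{-1}$, $\rh_\phi(\tau)=\tau^{-1}$, and $\int\log|q|\,d\PP(q)=0$.
\end{remark}

\subsection{Analysis of the heat equation}

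We need upper bounds on $\rh_\phi$. Results of this type are classical; see \cite{Fujita,Hayakawa,LN}. We give proofs, since our data may change sign and since we need the exact constant. The first lemma uses the test function method of \cite{MiPo,Zhang}.

\begin{lemma}\label{LEM:heat1}
Let $p=2$, and let $\phi\not\equiv0$ be a real-valued function in $\Sch(\R^d)$ with $d\le2$, or in $C^\infty(\T^d)$. Then $\rh_\phi(\tau)\to0$ as $\tau\to\infty$. If the domain is $\R$ and $\int\phi\,dx\ne0$, then $\rh_\phi(\tau)\lesssim\tau^{-1/2}$ for large $\tau$.
\end{lemma}

\begin{proof}
Since $\rh_{-\phi}=\rh_\phi$, we may assume that $\int\phi\,dx\ge0$. Let $v$ be the solution to \eqref{heat} with data $\eps\phi$, where $\eps>0$. On $\T^d$, the average $m$ of $v$ is positive for $\tau>0$ and satisfies $m'\ge m^2$. Hence $v$ is not global.

On $\R^d$, take a smooth function $0\le\chi\le1$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put
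\[
\chi_R=\chi\Big(\frac{\tau+|x|^2}{R^2}\Big)^6,\qquad
\Omega_R=\big\{\tau\ge0,\ \tfrac12R^2\le\tau+|x|^2\le R^2\big\}.
\]
Then $|\Omega_R|\sim R^{d+2}$ and
\begin{equation}\label{test}
R^2|(\partial_\tau+\Delta)\chi_R|+R|\nabla\chi_R|\lesssim\chi_R^{2/3}\mathbf 1_{\Omega_R}.
\end{equation}
If $v$ exists on $[0,R^2]$, we test \eqref{heat} against $\chi_R$ and apply the Cauchy-Schwarz inequality to get
\begin{equation}\label{test2}
\iint v^2\chi_R+\eps\int\phi\,\chi_R(0,x)\,dx\le CR^{\frac{d-2}2}\Big(\iint_{\Omega_R}v^2\chi_R\Big)^{\frac12}.
\end{equation}
Suppose that $v$ is global. Then \eqref{test2} shows that $\iint v^2\chi_R$ stays bounded as $R\to\infty$, so $v\in L^2([0,\infty)\times\R^d)$. The right-hand side of \eqref{test2} therefore tends to $0$, and $v\equiv0$. This is a contradiction. Since $\eps$ is arbitrary, the first claim follows.

If $d=1$ and $\int\phi\,dx>0$, then \eqref{test2} and Young's inequality give $\eps\lesssim R^{-1}$ for large $R$. This is the second claim.
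\end{proof}

\begin{lemma}\label{LEM:heat2}
Let $d(p-1)=2$, and let $\phi\in\Sch(\R^d)$ be real-valued with $\int\phi\,dx=1$. Then
\[
\limsup_{\tau\to\infty}\rh_\phi(\tau)^{p-1}\log\tau\le L.
\]
\end{lemma}

\begin{proof}
Fix $L'>L$. Suppose that the solution $v$ with data $\eps\phi$ exists on $[0,\tau^*]$, where $\log\tau^*=L'\eps^{1-p}$. It suffices to reach a contradiction for all small $\eps$. All times below lie in $[0,\tau^*]$. Let $G_\tau$ be the heat kernel, and note that $\int G_\tau^p\,dx=c_0/\tau$.

\smallskip\noindent
{\bf Part 1:} We first show that the negative part $v_-$ is negligible. Put
\[
V(\tau)=\int_0^\tau e^{(\tau-\tau')\Delta}v_-^p(\tau')\,d\tau'.
\]
Duhamel's formula gives
\begin{equation}\label{lower}
v(\tau)\ge\eps e^{\tau\Delta}\phi-V(\tau)+\int_0^\tau e^{(\tau-\tau')\Delta}v_+^p(\tau')\,d\tau'.
\end{equation}
The norm $|g|_\tau=\|g\|_{L^1}+(1+\tau)^{d/2}\|g\|_{L^\infty}$ satisfies
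\[
|e^{(\tau-\tau')\Delta}g|_\tau\lesssim|g|_{\tau'},\qquad
|g^p|_\tau\le\frac{|g|_\tau^p}{1+\tau},\qquad
|e^{\tau\Delta}\phi-G_\tau|_\tau\lesssim\tau^{-\frac12}\quad(\tau\ge1).
\]
By \eqref{lower}, $|v_-(\tau)|_\tau\le C\eps(1+\tau)^{-1/2}+|V(\tau)|_\tau$. Hence
\[
|V(\tau)|_\tau\lesssim\eps^p+\int_0^\tau|V(\tau')|_{\tau'}^p\frac{d\tau'}{1+\tau'}.
\]
Since $\eps^{p^2}\log\tau^*=o(\eps^p)$, a continuity argument yields
\begin{equation}\label{neg}
|V(\tau)|_\tau\lesssim\eps^p,\qquad|v_-(\tau)|_\tau\lesssim\eps.
\end{equation}

\smallskip\noindent
{\bf Part 2:} Next, we follow the growth of the positive part. Fix $\eta\in(0,1)$ with $(1-\eta)^{-p-2}L<L'$. Choose $R\ge1$, and then $\Lambda\ge1$, such that
\[
\int_{|y|\le R\sqrt{\tau}}G_\tau^p\,dy\ge(1-\eta)\frac{c_0}\tau,\qquad
G_{\tau-\tau'}(x-y)\ge(1-\eta)G_\tau(x),
\]
where the second inequality is required for $|x|\le R\sqrt\tau$, $|y|\le R\sqrt{\tau'}$, and $\tau'\le e^{-\Lambda}\tau$. By \eqref{neg}, there is $\tau_0\ge1$, independent of small $\eps$, such that
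\[
\eps e^{\tau\Delta}\phi-V(\tau)\ge(1-\eta)\eps G_\tau\qquad\text{for }\tau\ge\tau_0,\ |x|\le R\sqrt\tau.
\]
Set $\tau_k=\tau_0e^{k\Lambda/\eta}$ and $b=(1-\eta)^3c_0\Lambda/\eta$. Define $x_0=(1-\eta)\eps$ and $x_{k+1}=x_k+bx_k^p$. We claim that
\begin{equation}\label{ind}
v(\tau,x)\ge x_kG_\tau(x)\qquad\text{for }\tau\ge\tau_k,\ |x|\le R\sqrt\tau.
\end{equation}
The case $k=0$ follows from \eqref{lower}. Assume the claim up to $k$, and let $\tau\ge\tau_{k+1}$. For each $l\le k$, the interval $[\tau_l,e^{-\Lambda}\tau_{l+1}]$ has logarithmic length $(1-\eta)\Lambda/\eta$. It therefore contributes at least $bx_l^pG_\tau(x)$ to the integral in \eqref{lower}. Summing over $l$ gives the claim for $k+1$.

We have $x_k^{1-p}-x_{k+1}^{1-p}=(p-1)b+O(b^2x_k^{p-1})$. Also, $x_k$ passes from any fixed small value to any fixed large value in a bounded number of steps. Hence, for fixed $H$, the first $k$ with $x_k\ge H$ satisfies $(p-1)bk=(1+o(1))x_0^{1-p}$ as $\eps\to0$. For this $k$,
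\[
\log\tau_k=(1+o(1))(1-\eta)^{-p-2}L\eps^{1-p},
\]
and so $2\tau_k<\tau^*$ for small $\eps$.

\smallskip\noindent
{\bf Part 3:} We conclude with Kaplan's argument \cite{Kaplan}. For $1\le\theta\le2$, let
\[
\Phi(\theta)=\tau_k^{d/2}\int v(\theta\tau_k,x)\,G_{(3-\theta)\tau_k}(x)\,dx.
\]
By \eqref{neg}, $v_-\le\tau_k^{-d/2}$ on $[\tau_k,2\tau_k]$. Since $1+\frac d2=\frac{dp}2$, Jensen's inequality gives $\Phi'\ge\Phi_+^p-1$. By \eqref{ind}, $\Phi(1)\ge cH-1$ with an absolute constant $c>0$. If $H$ is a large absolute constant, then $\Phi$ cannot remain finite on $[1,2]$. This is the desired contradiction.
\end{proof}

\section{Small data existence and scattering}\label{SEC:PS}

Throughout this section, the domain is $\R^d$, and we translate time so that the data are given at $t=1$. The definition of $r_\phi$ is unchanged.

\subsection{Superpositions of point sources}

For $a>0$, let
\[
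K_a(x)=e^{-i\pi d/4}(4\pi a)^{-d/2}e^{i|x|^2/4a},\qquad \ft{K_a}(\xi)=e^{-ia|\xi|^2}.
\]
A \emph{source} is a point $P=(\s,y)\in[0,\infty)\times\R^d$. For $t>\s$, put
\[
E_P(t,x)=K_{t-\s}(x-y),\qquad
w_t(P)=\Big(1-\frac\s t\Big)^{-\frac d2}\Big(1+\frac{|y|}{\sqrt t}\Big).
\]
We write $E_0$ for the wave emitted by the source $(0,0)$. The weight $w_t(P)$ is a power series in $t^{-1/2}$ with non-negative coefficients and constant term $1$. Hence
\begin{equation}\label{weight}
0\le w_{t'}(P)-1\le(t/t')^{\frac12}\big(w_t(P)-1\big)\qquad\text{for }t'\ge t>\s.
\end{equation}

\begin{definition}
For $t>0$, let $\B_t$ be the weak-$*$ closure in $\Sch'(\R^d)$ of the set of finite sums
\[
\sum_kc_kE_{P_k}(t),\qquad P_k=(\s_k,y_k),\quad\s_k<t,\quad\sum_k|c_k|\,w_t(P_k)\le1.
\]
For $f\in\Sch'(\R^d)$, define $\|f\|_{X_t}=\inf\{A>0:f\in A\B_t\}\in[0,\infty]$.
\end{definition}

We record some consequences of the definition. The functions $E_P(t)/w_t(P)$ are bounded by $t^{-d/2}$. So $\B_t$ is a compact metrizable subset of $L^\infty$ in the weak-$*$ topology, which agrees on $\B_t$ with that of $\Sch'$. The Fourier transforms of these functions are bounded by $1$, with gradients bounded by $2t|\xi|+\sqrt t$. By the Arzel\`a-Ascoli theorem, every $f\in\B_t$ has a continuous Fourier transform, and $f\mapsto\ft f(\xi)$ is continuous on $\B_t$. In particular,
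\begin{equation}\label{X1}
\|f\|_{L^\infty}\le t^{-\frac d2}\|f\|_{X_t},\qquad\|\ft f\|_{L^\infty}\le\|f\|_{X_t}.
\end{equation}
Since $\B_t$ is closed and absolutely convex, the norm is lower semicontinuous on $\Sch'$. By the Hahn-Banach theorem, it satisfies Minkowski's inequality for weak integrals. Thus, for $0\le\s<t$,
\begin{equation}\label{X2}
\|e^{i(t-\s)\Delta}g\|_{X_t}\le\int w_t(\s,y)|g(y)|\,dy.
\end{equation}
Each $E_P$ is a free wave and $w_t(P)$ is non-increasing in $t$, so
\begin{equation}\label{X3}
\|e^{i(t'-t)\Delta}f\|_{X_{t'}}\le\|f\|_{X_t}\qquad\text{for }t'\ge t.
\end{equation}

\begin{remark}\label{REM:atoms}
Multiplication in $L^\infty$ is weak-$*$ continuous in each factor separately. By dominated convergence, a Duhamel integral of a product of free waves is also separately continuous in their data, when these range over the sets $\B_t$. Hence it suffices to verify the multilinear estimates below on the functions $E_P/w_t(P)$. One then passes to convex combinations and to limits, one argument at a time.
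\end{remark}

Let $P_j=(\s_j,y_j)$, $1\le j\le p$, be sources with $\s_j<t$, and let $a_j=t-\s_j$. Define functions of $t$ by
\begin{equation}\label{prod0}
\frac1a=\sum_j\frac1{a_j},\qquad\s=t-a,\qquad y=\sum_j\frac a{a_j}y_j,\qquad
\vartheta=\sum_j\frac{|y_j-y|^2}{4a_j}.
\end{equation}
Completing the square, we find
\begin{equation}\label{prod1}
i\prod_{j=1}^pE_{P_j}(t)=k\,E_{(\s,y)}(t),\qquad
k=\frac{ie^{-i\pi d(p-1)/4}}{(4\pi)^{d(p-1)/2}}\Big(\frac a{a_1\cdots a_p}\Big)^{\frac d2}e^{i\vartheta}.
\end{equation}
Here $0\le\s<t$, and $y$ is a convex combination of the $y_j$. Therefore
\[
|k|\,w_t(\s,y)\le t^{-d(p-1)/2}\prod_jw_t(P_j),
\]
and Remark \ref{REM:atoms} gives the product estimate
\begin{equation}\label{X4}
\|f_1\cdots f_p\|_{X_t}\le t^{-\frac{d(p-1)}2}\prod_{j=1}^p\|f_j\|_{X_t}.
\end{equation}

\begin{lemma}\label{LEM:exist}
Let $1\le t_0<t_1<\infty$. Suppose that $u(t_0)\in H^s$, $\|u(t_0)\|_{X_{t_0}}\le A$, and
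\[
2^pA^{p-1}\int_{t_0}^{t_1}t^{-\frac{d(p-1)}2}dt\le1.
\]
Then the solution to \eqref{NLS} exists on $[t_0,t_1]$ and satisfies $\|u(t)\|_{X_t}\le2A$ there.
\end{lemma}

\begin{proof}
By \eqref{X3}, \eqref{X4}, and induction, all Picard iterates obey the bound $2A$ in $X_t$. By \eqref{X1}, they are uniformly bounded in $L^\infty$. It follows from \eqref{tame} and the usual Gronwall iteration that they are bounded in $C([t_0,t_1];H^s)$ and converge in $C([t_0,t_1];L^2)$. The limit is bounded in $H^s$ and satisfies Duhamel's formula, so it is the $H^s$-solution. The bound in $X_t$ passes to the limit by lower semicontinuity.
\end{proof}

By \eqref{X2},
\begin{equation}\label{data}
\|\phi\|_{X_1}\le N(\phi):=\|(1+|x|)e^{-i\Delta}\phi\|_{L^1}.
\end{equation}
Applying Lemma \ref{LEM:exist} to multiples of $\phi$ and of $\overline\phi$, we obtain
\begin{equation}\label{ell}
r_\phi(t)\gtrsim\ell(t):=\Big(\int_1^{2+|t|}b^{-\frac{d(p-1)}2}db\Big)^{-\frac1{p-1}},\qquad t\in\R,
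\end{equation}
uniformly for $\phi$ in bounded subsets of $\Sch(\R^d)$.

\begin{remark}\label{REM:super}
If $d(p-1)>2$, then Lemma \ref{LEM:exist} gives global solutions whenever $N(\phi)$ and $N(\overline\phi)$ are small. This recovers, for Schwartz data, the known results for \eqref{NLS0} quoted in Section \ref{SEC:intro}.
\end{remark}

\subsection{Evolution of the spatial mean}

In the rest of this section, we assume that $d(p-1)=2$. The constant factor of $k$ in \eqref{prod1} is then $\frac1{4\pi}$. If all $P_j$ are $(0,0)$, we have
\begin{equation}\label{model}
k=\frac{c_0}t,\qquad\s=\Big(1-\frac1p\Big)t,\qquad y=0.
\end{equation}
Given $t_0\le t\le2t_0$, define
\[
D(u_1,\dots,u_p)=i\int_{t_0}^te^{i(t-t')\Delta}\prod_{j=1}^pu_j(t')\,dt',\qquad D_0=D(E_0,\dots,E_0).
\]
By \eqref{X3}, \eqref{X4}, and \eqref{model},
\begin{equation}\label{D1}
\|D(u_1,\dots,u_p)\|_{X_t}\le\prod_{j=1}^p\sup_{t_0\le t'\le t}\|u_j(t')\|_{X_{t'}},\qquad
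\ft{D_0}(0)=c_0\log\frac t{t_0}.
\end{equation}
The following lemma says that old free waves interact only through their means.

\begin{lemma}\label{LEM:key}
Let $1\le t_1,\dots,t_p\le t_0\le t\le2t_0$. Suppose that $u_j(t')=e^{i(t'-t_j)\Delta}f_j$ with $\|f_j\|_{X_{t_j}}\le1$. Then
\[
\Big\|D(u_1,\dots,u_p)-\prod_{j=1}^p\ft{f_j}(0)\cdot D_0\Big\|_{X_t}\lesssim\sum_{j=1}^p\Big(\frac{t_j}{t_0}\Big)^{\frac12}.
\]
\end{lemma}

\begin{proof}
By Remark \ref{REM:atoms}, we may take $u_j=E_{P_j}/w_{t_j}(P_j)$ with $\s_j<t_j$. By \eqref{weight},
\[
\eta:=\prod_jw_{t_0}(P_j)-1\le\sum_j\Big(\frac{t_j}{t_0}\Big)^{\frac12}\prod_lw_{t_l}(P_l).
\]
It is therefore enough to prove that
\begin{equation}\label{key1}
\|D(E_{P_1},\dots,E_{P_p})-D_0\|_{X_t}\lesssim\eta.
\end{equation}
Since $d(p-1)=2$, this estimate is invariant under parabolic scaling, and we can assume that $t_0=1$. By \eqref{D1}, the left-hand side is at most $\eta+2$. So we can also assume that $\eta$ is small.

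We now have $\s_j+|y_j|\lesssim\eta$. Hence the functions $k$, $\s$, $y$ in \eqref{prod0} and \eqref{prod1} differ from those in \eqref{model} by $O(\eta)$ in $C^2([1,2])$. In particular, we can use $\s$ as the variable of integration:
\[
D(E_{P_1},\dots,E_{P_p})=\int_Jg(\s)\,e^{i(t-\s)\Delta}\delta_{y(\s)}\,d\s,\qquad
D_0=\int_{J_0}g_0(\s)\,e^{i(t-\s)\Delta}\delta_0\,d\s.
\]
Here $J$ and $J_0$ are intervals in $[0,\frac34t]$, because $1-\frac1p\le\frac23$. Moreover,
\[
\|g\|_{C^1(J)}\lesssim1,\qquad\|y\|_{C^1(J)}\lesssim\eta,\qquad\|g\mathbf 1_J-g_0\mathbf 1_{J_0}\|_{L^1}\lesssim\eta.
\]
By the last bound, replacing $g_0\mathbf 1_{J_0}$ by $g\mathbf 1_J$ changes $D_0$ by $O(\eta)$ in $X_t$. It remains to estimate
\[
F=\int_Jg(\s)\,e^{i(t-\s)\Delta}(\delta_{y(\s)}-\delta_0)\,d\s.
\]

Let $\Gamma$ be the kernel of $(1-\Delta)^{-1}$, and put $\gamma_\s=g(\s)\big(\Gamma(\cdot-y(\s))-\Gamma\big)$. Since $(1+|x|)\nabla\Gamma\in L^1(\R^d)$, we have
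\[
\|(1+|x|)\gamma_\s\|_{L^1}+\|(1+|x|)\partial_\s\gamma_\s\|_{L^1}\lesssim\eta.
\]
We use the identity $(1-\Delta)e^{i(t-\s)\Delta}=(1-i\partial_\s)e^{i(t-\s)\Delta}$ and integrate by parts:
\[
F=\int_Je^{i(t-\s)\Delta}(1-\Delta)\gamma_\s\,d\s
=\int_Je^{i(t-\s)\Delta}(\gamma_\s+i\partial_\s\gamma_\s)\,d\s-i\Big[e^{i(t-\s)\Delta}\gamma_\s\Big]_{\partial J}.
\]
By \eqref{X2}, each term on the right is $O(\eta)$ in $X_t$. This proves \eqref{key1}.
\end{proof}

We apply this lemma on dyadic time intervals. For a solution $u$ on $[1,2^j]$, let $h_0=u(1)$ and $h_l=u(2^l)-e^{i2^{l-1}\Delta}u(2^{l-1})$ for $1\le l\le j$. Define
\[
m_j=\ft u(2^j,0),\qquad A_j=\sum_{l=0}^j\|h_l\|_{X_{2^l}},\qquad
B_j=\sum_{l=0}^j2^{-\frac{j-l}2}\|h_l\|_{X_{2^l}}.
\]

\begin{lemma}\label{LEM:step}
There are absolute constants $\delta,C>0$ such that the following holds. If $A_j\le\delta$, then $u$ extends to $[1,2^{j+1}]$. For $2^j\le t\le2^{j+1}$, we have $\|u(t)\|_{X_t}\le2A_j$ and
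\begin{equation}\label{step1}
\big|\ft u(t,0)-m_j-c_0m_j^p\log(2^{-j}t)\big|\le CA_j^{p-1}\big(|m_j|^p+B_j\big).
\end{equation}
Moreover,
\begin{equation}\label{step2}
B_{j+1}\le\tfrac34B_j+C|m_j|^p.
\end{equation}
\end{lemma}

\begin{proof}
Existence and the bound $2A_j$ follow from Lemma \ref{LEM:exist}. On $[2^j,2^{j+1}]$, write $u=u^{\rm lin}+h$, where
\[
u^{\rm lin}(t)=\sum_{l=0}^je^{i(t-2^l)\Delta}h_l,\qquad h(t)=D(u,\dots,u),\qquad t_0=2^j.
\]
Let $H=\sup_t\|h(t)\|_{X_t}$, which is finite. We expand $D(u^{\rm lin},\dots,u^{\rm lin})$ and apply Lemma \ref{LEM:key} to each term, noting that $m_j=\sum_l\ft{h_l}(0)$. The terms of $D(u,\dots,u)$ that contain $h$ are bounded by \eqref{D1}. This gives
\begin{equation}\label{step3}
\|h(t)-m_j^pD_0\|_{X_t}\lesssim A_j^{p-1}(B_j+H).
\end{equation}
For small $\delta$, we conclude that $H\lesssim|m_j|^p+A_j^{p-1}B_j$. Since $B_{j+1}\le2^{-1/2}B_j+H$, we obtain \eqref{step2}. Evaluating the Fourier transform in \eqref{step3} at $\xi=0$ gives \eqref{step1}.
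\end{proof}

\begin{proposition}\label{PROP:mean}
Let $\phi\in\Sch(\R^d)$ with $\int\phi\,dx=1$. There are $C_0,\eps_0>0$, depending only on an upper bound for $N(\phi)$, with the following property. Let $z\in\C$ with $0<\eps=|z|<\eps_0$, and let $t\ge1$ satisfy
\begin{equation}\label{dist}
\dist\big(z^{1-p},[0,L^{-1}\log t]\big)\ge C_0\log\tfrac1\eps.
\end{equation}
Then the solution to \eqref{NLS} with $u(1)=z\phi$ exists on $[1,t]$, and
\begin{equation}\label{mean1}
\|u(t)\|_{X_t}^{p-1}\lesssim\frac1{\log\frac1\eps},\qquad
|\ft u(t,0)|^{1-p}\sim\big|z^{1-p}-L^{-1}\log t\big|.
\end{equation}
\end{proposition}

\begin{proof}
The implicit constants below depend on the bound for $N(\phi)$ but not on $C_0\ge1$. Let $n=\lfloor\log_2t\rfloor$ and $\kappa=L^{-1}\log2<1$. Put
\[
\zeta_j=z^{1-p}-\kappa j,\qquad\rho_j=\min_{0\le l\le j}|\zeta_l|.
\]
By \eqref{dist}, $\rho_n\ge C_0\log\frac1\eps\ge1$. Hence
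\begin{equation}\label{slow}
|\zeta_j|\le(1+|j-l|)\,|\zeta_l|\qquad\text{for }j,l\le n.
\end{equation}
Let $j_*$ minimize $|\zeta_j|$ over all integers $j\ge0$. Then $|\zeta_j|$ decreases up to $j_*$ and increases afterwards. Since $\kappa|j-j_*|\le|\zeta_j|+|\zeta_{j_*}|$, we have
\begin{equation}\label{jstar}
|j-j_*|\lesssim|\zeta_j|,\qquad\text{and in particular }j_*\lesssim\eps^{1-p}.
\end{equation}

We show by induction on $j\le n$ that $u$ exists on $[1,2^j]$, that $A_l\le\delta$ for $l<j$, and that
\begin{equation}\label{hyp}
|m_l^{1-p}-\zeta_l|\le\tfrac12|\zeta_l|\qquad\text{for }l\le j.
\end{equation}
For $j=0$, this holds because $m_0=z$. Assume it for some $j\le n$. Then $|m_l|\sim|\zeta_l|^{-1/(p-1)}$ for $l\le j$. We have $B_0\lesssim\eps$ by \eqref{data}. Iterating \eqref{step2} and using \eqref{slow}, we get
\[
B_l\lesssim(\tfrac34)^l\eps+|m_l|^p\qquad\text{for }l\le j.
\]
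By \eqref{jstar}, it follows that for $l\le j$,
\begin{equation}\label{Abound}
A_l\le\sum_{l'=0}^lB_{l'}\lesssim\eps+\sum_{l'\in\Z}\big(\rho_l+|l'-j_*|\big)^{-\frac p{p-1}}\lesssim\rho_l^{-\frac1{p-1}}.
\end{equation}
Thus $A_j\le\delta$ if $\eps_0$ is small, and $u$ extends to $[1,2^{j+1}]$.

By \eqref{slow}, $\rho_l^{-1}\le(1+l)\eps^{p-1}$ and $|m_l|^{-p}\lesssim(1+l)^2\eps^{-p}$. Hence the right-hand side of \eqref{step1} at step $l\le j$ is $O(\theta_l|m_l|^p)$, where
\[
\theta_l=\rho_l^{-1}+(1+l)^3(\tfrac34)^l\lesssim1.
\]
Therefore $m_{l+1}=m_l\big(1+m_l^{p-1}(c_0\log2+O(\theta_l))\big)$. Since $|m_l|^{p-1}\le2\rho_l^{-1}$ is small, Taylor expansion gives
\[
m_{l+1}^{1-p}=m_l^{1-p}-\kappa+O(\theta_l).
\]
We sum over $l\le j$. If $l\le j_*$, then $\rho_l=|\zeta_l|\gtrsim1+j_*-l$. If $j_*<l\le j$, then $\rho_l=\rho_j$. Hence
\[
|m_{j+1}^{1-p}-\zeta_{j+1}|\lesssim\log\frac1\eps+\frac{(j-j_*)_+}{\rho_j}.
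\]
If $j+1\le n$, then by \eqref{dist} and \eqref{jstar} the right-hand side is $O(C_0^{-1}|\zeta_{j+1}|)$. For large $C_0$, this closes the induction.

The argument with $j=n$ shows that $u$ exists on $[1,2^{n+1}]$ and that $\ft u(t,0)=m_n+O(|m_n|^p)$. Now \eqref{mean1} follows from Lemma \ref{LEM:step}, \eqref{hyp}, and \eqref{Abound}.
\end{proof}

The left-hand side of \eqref{dist} is at least $|z|^{1-p}-L^{-1}\log t$. Applying the proposition to $\phi$ and to $\overline\phi$, we conclude that
\begin{equation}\label{sharplow}
\liminf_{|t|\to\infty}r_\phi(t)^{p-1}\log|t|\ge L\qquad\text{if }\int\phi\,dx=1.
\end{equation}

\subsection{Scattering}

\begin{lemma}\label{LEM:scat}
There is an absolute constant $\delta_1>0$ such that the following holds. Let $u\in C([1,\infty);H^2)$ solve \eqref{NLS} with $\|u(t)\|_{X_t}\le\delta_1$ for all $t\ge1$. Then $f(t)=e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\infty$, at the rate $O(t^{-1/80})$.
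\end{lemma}

\begin{proof}
Let $\nu=\frac1{20}$. We first show that
\begin{equation}\label{scat1}
|\ft f(t_1,\xi)-\ft f(t,\xi)|\lesssim t^{-\frac12-\frac\nu2}\qquad
\text{for }t\le t_1\le t+\sqrt t,\quad t^{-\nu}\le|\xi|\le t^\nu.
\end{equation}
For $t'\in[t,t_1]$, the estimates \eqref{X3} and \eqref{X4} give $\|u(t')-e^{i(t'-t)\Delta}u(t)\|_{X_{t'}}\lesssim t^{-1/2}$. So, in Duhamel's formula on $[t,t_1]$, we may replace $u(t')$ by the free wave $e^{i(t'-t)\Delta}u(t)$, with an error $O(t^{-1})$ in $X_{t_1}$. By \eqref{X1}, Remark \ref{REM:atoms}, and \eqref{prod1}, it remains to prove that
\begin{equation}\label{scat2}
\Big|\int_t^{t_1}k(t')\,e^{i\s(t')|\xi|^2-iy(t')\cdot\xi}\,dt'\Big|\lesssim t^{-\frac12-\frac\nu2}\prod_jw_t(P_j)
\end{equation}
for all sources with $\s_j<t$. On $[t,t_1]$, we have
\[
|k|\le\frac1t\Big(\frac at\Big)^{\frac d2}\prod_j\frac{w_t(P_j)}{1+|y_j|/\sqrt t},\qquad a\le\min_ja_j\le2t.
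\]
This already gives \eqref{scat2} if $t-\s_j\le t^{1-\nu}$ or $|y_j|\ge t^{\frac12+\nu}$ for some $j$.

In the remaining case, the numbers $\lambda_j=a/a_j$ have sum $1$ and satisfy $\lambda_j\gtrsim t^{-\nu}$ and $|\lambda_j'|\lesssim t^{\nu-1}$. Differentiating \eqref{prod0}, we get
\[
\s'=1-\sum_j\lambda_j^2\ge\min_j\lambda_j\gtrsim t^{-\nu},\qquad
\vartheta'=-\sum_j\frac{|y_j-y|^2}{4a_j^2}.
\]
Consequently,
\[
\frac{|\s''|}{\s'}+\frac{|k'|}{|k|}\lesssim t^{4\nu-1},\qquad|y'\cdot\xi|\lesssim t^{3\nu-\frac12}.
\]
We integrate by parts once, using the factor $e^{i\s|\xi|^2}$ and the bound $\s'|\xi|^2\gtrsim t^{-3\nu}$. The left-hand side of \eqref{scat2} is then
\[
\lesssim t^{3\nu}\big(1+\sqrt t\cdot t^{3\nu-\frac12}\big)\sup|k|\lesssim t^{6\nu-1}\prod_jw_t(P_j).
\]
This proves \eqref{scat2}, and hence \eqref{scat1}.

Now let $t\le t_1\le2t$. Adding $O(\sqrt t)$ instances of \eqref{scat1}, we get $|\ft f(t_1,\xi)-\ft f(t,\xi)|\lesssim t^{-\nu/2}$ for $t^{-\nu}\le|\xi|\le t^{\nu/4}$. Since $d\le2$, these frequencies contribute $O(t^{-\nu/4})$ to $\|f(t_1)-f(t)\|_{L^2}$. The lower frequencies contribute $O(t^{-\nu/2})$, because $|\ft f|\le\delta_1$. Finally, \eqref{tame}, \eqref{X1}, and Gronwall's inequality give $\|u(t)\|_{H^2}\le t^{\nu/4}\|u(1)\|_{H^2}$ if $\delta_1$ is small. So the higher frequencies contribute $O(t^{-\nu/4})$. Summing over dyadic intervals completes the proof.
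\end{proof}

\section{Proofs of Theorems \ref{THM:1}, \ref{THM:2}, and \ref{THM:3}}\label{SEC:proof}

We return to the initial time $t=0$.

\begin{proof}[Proof of Theorem \ref{THM:1}]
We begin with (i) and (iii). Suppose that $T_*(\eps\phi)=\infty$. By Lemma \ref{LEM:disc}, $r_\phi(t)>\eps$ for all $t>0$. Since $\phi$ is real-valued, time reversal gives $r_\phi(-t)=r_\phi(t)$. Then \eqref{comp1} yields $\rh_\phi(\tau)\ge\eps$ for all $\tau>0$. This contradicts Lemma \ref{LEM:heat1} if $p=2$, and Lemma \ref{LEM:heat2}, applied to a multiple of $\phi$, if $p=3$.

We turn to (ii). In the cases \eqref{cases}, the function $\ell$ in \eqref{ell} tends to $0$ at infinity. It satisfies $\ell(\tau q)\ge\ell(\tau)/(1+|q|)$, because the integrand in its definition is decreasing. By Lemmas \ref{LEM:heat1} and \ref{LEM:heat2}, $\rh_\phi(\tau)\lesssim\ell(\tau)$ for large $\tau$. Fix $\rho\ge0$, and let $\phi_\theta=\phi+\rho e^{i\theta}\psi$. From \eqref{comp2} and \eqref{ell}, we obtain, for large $\tau$,
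\begin{equation}\label{final}
\int_0^{2\pi}\!\!\int_\R\log\frac{r_{\phi_\theta}(\tau q)}{\ell(\tau)}\,d\PP(q)\,\frac{d\theta}{2\pi}\le C,\qquad
\log\frac{r_{\phi_\theta}(\tau q)}{\ell(\tau)}\ge-C-\log(1+|q|).
\end{equation}
If $\inf_{t>0}r_{\phi_\theta}(t)>0$, then the integrand tends to $+\infty$ as $\tau\to\infty$ for every $q>0$. By Fatou's lemma, this can happen only for $\theta$ in a null set.

Since $\rho$ is arbitrary, Fubini's theorem shows that, for almost every $\mu\in\C$, we have $r_{\phi+\mu^{-1}\psi}(t)\to0$ as $t\to+\infty$. This property is preserved when the profile is multiplied by $\mu\neq0$. Now (ii) follows from Lemma \ref{LEM:disc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
For $0\le q\le1$, we have $r_\phi(\tau q)\ge r_\phi(\tau)$. Also, $\PP([0,1])=\frac14$. Hence \eqref{final} with $\rho=0$ gives $r_\phi(\tau)\lesssim\ell(\tau)$ for large $\tau$. If $(d,p)=(1,2)$, this and \eqref{ell} show that $r_\phi(t)\sim t^{-1/2}$. Lemma \ref{LEM:disc} then yields $T_*(\eps\phi)\sim\eps^{-2}$.

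Now let $d(p-1)=2$, and put
\[
g_\tau(q)=\log\big(L^{-1}r_\phi(\tau q)^{p-1}\log\tau\big).
\]
By \eqref{comp1} and Lemma \ref{LEM:heat2}, $\limsup_{\tau\to\infty}\int g_\tau\,d\PP\le0$. By \eqref{sharplow}, $\liminf_{\tau\to\infty}g_\tau(q)\ge0$ for every $q\ne0$. By \eqref{final}, the functions $g_\tau$ have a common integrable lower bound for large $\tau$. Applying Fatou's lemma on $\R\setminus[0,1]$, we get
\[
\frac14\limsup_{\tau\to\infty}g_\tau(1)\le\limsup_{\tau\to\infty}\int_0^1g_\tau\,d\PP\le0.
\]
Thus $r_\phi(t)^{p-1}\log t\to L$ as $t\to+\infty$. Take $t=\exp(L'\eps^{1-p})$ in Lemma \ref{LEM:disc}. For small $\eps$, we find that $T_*(\eps\phi)>t$ if $0<L'<L$, and $T_*(\eps\phi)\le t$ if $L'>L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:3}]
Let $z=\eps e^{i\al}$. We have
\[
\dist\big(z^{1-p},[0,\infty)\big)\gtrsim\eps^{1-p}\dist\big((p-1)\al,2\pi\Z\big).
\]
Hence, if $C$ is large, \eqref{cusp} implies \eqref{dist} for all $t\ge1$. After a translation in time, Proposition \ref{PROP:mean} gives global existence and the estimate on $\ft u(t,0)$. For small $\eps_0$, it also gives $\|u(t)\|_{X_{1+t}}\le\min(1,\delta_1)$ for all $t\ge0$. The decay in $L^\infty$ follows from \eqref{X1}, and scattering follows from Lemma \ref{LEM:scat}.
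\end{proof}

\appendix

\section{Small data blowup for a derivative nonlinearity}\label{SEC:APP}

Here we prove Theorem \ref{THM:4}. With $u=2iv$ and $\tau=it$, the equation \eqref{dNLS2} becomes
\begin{equation}\label{Burgers}
\partial_\tau v=\dx^2v+2v\dx v+4\beta v^3.
\end{equation}
The Cole-Hopf transformation no longer linearizes this equation, but it removes the loss of derivative. Namely, $v=\dx W/W$ solves \eqref{Burgers} if
\begin{equation}\label{W}
\partial_\tau W=\dx^2W+\mathcal N(W),\qquad
\mathcal N(W)=4\beta\,W\int_{-\infty}^x\Big(\frac{\dx W}W\Big)^3dy.
\end{equation}
We take the data $W|_{\tau=0}=\exp\big(z\int_{-\infty}^x\phi\,dy\big)$, so that $v|_{\tau=0}=z\phi$.

We solve \eqref{W} in the Banach algebra $\ZZ=\{W\in L^\infty(\R):\dx W\in H^2(\R)\}$. For $\RE\tau\ge0$, we have $|e^{-\tau\xi^2}-1|\lesssim|\tau|^{1/2}|\xi|$. Hence $e^{\tau\dx^2}$ acts on $\ZZ$ with norm $O((1+|\tau|)^{1/2})$. It is strongly continuous in $\tau$, and holomorphic for $\RE\tau>0$. The map $\mathcal N$ is holomorphic on the open set of invertible elements of $\ZZ$. It is bounded and Lipschitz on sets where the pair $\mathbf W=(W,W^{-1})$ is bounded in $\ZZ^2$. So the local theory recalled in Subsection \ref{SUBSEC:comp} holds for \eqref{W}, and a solution continues as long as $\mathbf W$ stays bounded.

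Suppose that the solution along $\tau=it$, $t\ge0$, is global for all $|z|=\frac\eps2$. The proof of Lemma \ref{LEM:disc}, applied to $\mathbf W$, extends this to all $|z|\le\frac\eps2$. Complex conjugation then extends it to $t\le0$.

Let $\mathbf W_n(\tau)$ be the Taylor coefficients of $\mathbf W$ at $z=0$. They are determined recursively, as in \eqref{Picard}, so they are continuous for $\RE\tau\ge0$ and holomorphic for $\RE\tau>0$. Since $\mathcal N(1+V)=O(\|V\|_\ZZ^3)$, the contraction argument along the segment $[0,\tau]$ gives a solution close to $1$ whenever $|z|\le c(1+|\tau|)^{-2}$. By Cauchy's estimate,
\[
\|\mathbf W_n(\tau)\|_{\ZZ^2}\le\big(C(1+|\tau|)\big)^{2n},\qquad n\ge1.
\]
We repeat the proof of \eqref{comp1} with this bound in place of \eqref{apriori}. It shows that $\sum_nz^n\mathbf W_n$ converges in $C([0,\tau];\ZZ^2)$ for all $\tau>0$ and $|z|<\frac\eps2$. By analytic continuation from small $z$, the two components of the sum are inverse to each other, and the first one solves \eqref{W}.

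Taking $z=\frac\eps4$, we obtain a real-valued solution $v\in C([0,\infty);H^2)$ to the parabolic equation \eqref{Burgers} with data $\frac\eps4\phi$. It solves a linear heat equation whose potential $2\dx v+4\beta v^2$ is bounded on finite time intervals, so $v\ge0$. We test \eqref{Burgers} against $\chi_R$. By \eqref{test}, $|\Omega_R|\sim R^3$, and H\"older's inequality,
\[
4\beta\iint v^3\chi_R\lesssim\Big(\iint_{\Omega_R}v^3\chi_R\Big)^{\frac13}+\Big(\iint_{\Omega_R}v^3\chi_R\Big)^{\frac23}.
\]
As in Lemma \ref{LEM:heat1}, this gives first $v\in L^3([0,\infty)\times\R)$ and then $v\equiv0$, a contradiction.

Hence there are $z$ with $|z|=\frac\eps2$ and $T<\infty$ such that $\mathbf W$ exists and is unbounded along $\tau=it$, $0\le t<T$. We have $W=e^h$, where $\dx h=v$ and
\[
\dt h=i\Big(\dx v+v^2+4\beta\int_{-\infty}^xv^3\,dy\Big).
\]
If $v$ were bounded in $H^2$ on $[0,T)$, then $h$ would be bounded in $\ZZ$, and so would $W$ and $W^{-1}$. Therefore $u=2iv$ is unbounded in $H^2$. Its initial value is $2iz\phi=\eps e^{i\al}\phi$ for some $\al\in\R$. This proves Theorem \ref{THM:4}.

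\begin{remark}\label{REM:CH}
If $\beta=0$, then \eqref{W} is linear. The free evolution of the Heaviside function is a Fresnel integral, which is uniformly bounded. Hence $\|W-1\|_{L^\infty}\lesssim\|\dx W|_{t=0}\|_{L^1}$ for all $t$. If the Schwartz function $u|_{t=0}$ is small in $L^1(\R)$, then $W$ stays away from zero and $u=2i\dx W/W$ is a global solution to \eqref{dNLS}. This is the analogue on the line of the argument in \cite[Section 3]{CGKO}.
\end{remark}

\end{document}
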